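\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator*{\hocolim}{hocolim}
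\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title[A Splitting Principle for Shimura Varieties]{A Splitting Principle for Shimura Varieties and Partial Galois Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in a range of degrees growing linearly with $p$, the flag bundle over a unitary Shimura variety of signature $(p,q)$ is a homotopy colimit of products of $q$ ball quotients.
Its cohomology complex in this range therefore carries $q$ commuting Galois actions, like that of a moduli space of shtukas with $q$ legs.
The same construction proves the plectic conjecture of Nekov\'a\v{r} and Scholl, in a stable range and for an explicit open subgroup, for orthogonal and unitary Shimura varieties.
It also gives Galois actions on the cohomology of non-algebraic arithmetic quotients.
As an application, the low-degree mod $\ell$ cohomology of a unitary Shimura variety of signature $(p,q)$ with $q\ge2$ has only abelian Galois constituents, for every prime $\ell$.
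\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The shtukas introduced by Drinfeld \cite{Dri80} can have any number $r$ of legs, which move independently on a curve.
Partial Frobenius morphisms then make the cohomology of their moduli space a representation of a product of $r$ Galois (or Weil) groups.
This structure underlies the Langlands parametrization over function fields \cite{Laf18}.
Shtukas with $r$ legs are also the setting in which the Gross-Zagier formula and the arithmetic Siegel-Weil formula extend to $r$-th derivatives \cite{YZ17,FYZ24}.

\subsection{A Problem posed by Nekov\'a\v{r} and Scholl}
Over a totally real field $F$, the real places behave in some respects like independent legs.
An example is the proof by Bruinier, Li and Yang \cite{BLY} of the Gross-Zagier conjecture on higher Green functions.
Its main step separates the contributions of the two real places of a real quadratic field, of which the incoherent Eisenstein series only sees the sum.
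Nekov\'a\v{r} and Scholl have proposed that such a separation of places is a general feature of Shimura varieties.

\begin{conjecture}[{\cite[Section 6]{NS16}}]\label{conj:NS}
Let $X$ be a Shimura variety for a group $\Res_{F/\Qb}H$, with Hodge cocharacter $\mu$.
The Galois action on the \'etale cohomology complex of $X$ extends canonically to the stabilizer of the class of $\mu$ in the plectic group $\mathrm{Aut}_F(F\otimes\Qbar)$.
\end{conjecture}

Up to finite index, this stabilizer is a product of Galois groups, one for each real place.
So the conjecture has no content for $F=\Qb$.
The analogy with shtukas suggests a further question: can there be several independent legs at the \textit{same} real place?
In this paper, we treat both problems in a stable range of degrees.

Let $V$ be a non-degenerate quadratic space over $E=F$, or a non-degenerate hermitian space over a CM quadratic extension $E/F$.
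Denote its isometry group by $H=H_V$.
For each real place $v$ of $F$, fix an embedding $E\to\Cb$ above $v$, with image $E_v\subset\Qbar$.
Let $(p_v,q_v)$ be the signature of $V_v:=V\otimes_{F,v}\Rb$, and put $p(V):=\min_vp_v$.

A \textit{leg} is a pair $i=(v_i,e_i)$ of a real place and a positive integer.
A finite family $I$ of legs, in which repetitions are allowed, \textit{fits} $V$ if $\sum_{v_i=v}e_i\le q_v$ for all $v$.
It is \textit{complete} if equality always holds.
We set
\[
d_i:=\begin{cases}1,&\text{if $E\ne F$ and $e_i=1$,}\\ e_i+1,&\text{otherwise,}\end{cases}
\qquad c(I):=\sum_{i\in I}d_i+\max_{i\in I}d_i.
\]
A subspace $U\subset V$ has \textit{type $i$} if it is non-degenerate of dimension at least $d_i$, has signature $(\dim U-e_i,e_i)$ at $v_i$, and is positive definite at the other real places.

Let $\Db_I(V)$ be the manifold of tuples $(z_i)_{i\in I}$, where $z_i\subset V_{v_i}$ is negative definite of dimension $e_i$, and subspaces at the same place are mutually orthogonal.
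When $E=F$ and $e_i=2$, the plane $z_i$ is also oriented.
Let $K\subset H(\hat F)$ be a compact open subgroup.
We always assume that it is \textit{small}, i.e.\ contained in the principal congruence subgroup of some level $M\ge3$ of an $\mathcal O_E$-lattice.
For a non-empty complete family $I$, define
\begin{equation}\label{eq:F}
\Fc_K:=H(F)\backslash\big(\Db_I(V)\times H(\hat F)/K\big).
\end{equation}

If $I$ consists of one leg $(v,q_v)$ for each $v$ with $q_v>0$, this is the usual locally symmetric space, denoted by $X_K=X(V)_K$.
It is a Shimura variety when $E\ne F$, or when $E=F$ and all $q_v\in\{0,2\}$.
It then has a canonical model over the compositum $E_V$ of the fields $E_v$ with $q_v>0$.
At the other extreme, if $E\ne F$ and all $e_i=1$, then $\Fc_K$ is the bundle of full flags in the tautological negative bundles on $X_K$.
In this case $c(I)=q+1$ with $q:=\sum_vq_v$.

We call a leg \textit{algebraic} if $E\ne F$ or $e_i=2$.
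For $U$ of type $i$, the space $X(U)_{K'}$ is then a variety over $E_i:=E_{v_i}$.

\begin{theorem}[Splitting Principle]\label{thm:split}
There are a small category $\Jc$, functors $Y_i$ on $\Jc$ for $i\in I$, and compatible maps $\prod_iY_i\to\Fc_K$ with the following properties.
\begin{enumerate}
\item Each value of $Y_i$ is a space $X(U)_{K'}$ with $U\subset V$ of type $i$. If $i$ is algebraic, then $Y_i$ is a functor to smooth varieties over $E_i$.
\item For every integer $N\ge0$ with $p(V)\ge(N+1)c(I)$, the map
\[
\hocolim_{\Jc}\prod_{i\in I}Y_i\longrightarrow\Fc_K
\]
of topological spaces is $N$-connected.
\end{enumerate}
\end{theorem}

The transition maps of this diagram are products of maps between the factors.
One can therefore conjugate each factor by its own Galois automorphism. Denote
\[
\Gc_I:=\prod_{i\text{ algebraic}}\Gal(\Qbar/E_i),
\]
and write $\sigma^{(i)}\in\Gc_I$ for the element $\sigma$ placed in the $i$-th factor.

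\begin{theorem}[Partial Galois Actions]\label{thm:galois}
Suppose that $p(V)\ge(N+1)c(I)$, and let $\Lambda=\Zb/n\Zb$ with $n\ge1$.
The complex $\tau^{<N}R\Gamma(\Fc_K,\Lambda)$ has a canonical lift to the derived category of discrete $\Lambda[\Gc_I]$-modules.
The resulting action on $H^j(\Fc_K,\Lambda)$ for $j<N$ has the following properties.
\begin{enumerate}
\item It respects cup products, and pullback by Hecke translations $\Fc_{K'}\to\Fc_K$.
\item Suppose that $z_i$ is a complex line or an oriented real plane, and let $c_i\in H^2(\Fc_K,\Lambda)$ be the Euler class of the bundle with fiber $z_i$. If $N>2$, then $\Gc_I$ acts on $c_i$ by the inverse cyclotomic character of the $i$-th factor.
\item Suppose that $i$ and $i'$ are two copies of the same algebraic leg, and let $s$ be the involution of $\Fc_K$ exchanging $z_i$ and $z_{i'}$. Then $s^*\sigma^{(i)}=\sigma^{(i')}s^*$.
\item Suppose that all legs are algebraic and $X_K$ is a Shimura variety. Then pullback by $\Fc_K\to X_K$ is equivariant, already on the truncated complexes, for the diagonal subgroup $\Gal(\Qbar/E_V)\subset\Gc_I$.
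\end{enumerate}
\end{theorem}

Taking one leg at each indefinite place, we obtain a stable form of Conjecture \ref{conj:NS}.

\begin{corollary}\label{cor:plectic}
Let $X_K$ be an orthogonal or unitary Shimura variety as above, $I=\{(v,q_v):q_v>0\}$, and $p(V)\ge(N+1)c(I)$.
Then the action of $\Gal(\Qbar/E_V)$ on $\tau^{<N}R\Gamma(X_{K,\Qbar},\Zb/n\Zb)$ extends canonically to $\prod_{q_v>0}\Gal(\Qbar/E_v)$.
\end{corollary}

\begin{remark}
Theorem \ref{thm:galois} is not contained in Conjecture \ref{conj:NS}.
For $E$ imaginary quadratic and $V$ of signature $(p,q)$, it gives an action of $\Gal(\Qbar/E)^q\rtimes S_q$ on the cohomology of the flag bundle in degrees $j\le\frac p{q+1}-2$.
By (2), the $q$ Chern roots are scaled by $q$ independent cyclotomic characters.
\end{remark}

\begin{remark}
The space $\Fc_K$ need not be algebraic.
For a quadratic space of signature $(p,2r)$ over $\Qb$ and $r$ legs of size 2, it is a flag bundle over a quotient of the weight two period domain with $h^{2,0}=r$.
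Such quotients are not algebraic for $r\ge2$ and $p\ge3$ \cite{GRT14}, yet we obtain an action of $\Gal(\Qbar/\Qb)^r$.
One can also take $q_v=2$ at one place and $q_v=1$ at the others.
This gives a Galois action for higher dimensional versions of the partly holomorphic spaces used to define Darmon's ATR points \cite[Chapter 8]{Dar04}.
\end{remark}

Several legs at one place have a consequence for the ordinary Galois action on the Shimura variety itself.

\begin{theorem}\label{thm:abelian}
Let $V$ be hermitian with $q>0$ and $q_v\ne1$ for all $v$. Suppose that
\[
(j+2)(q+1)\le p(V).
\]
Then for every $n\ge1$ and every small $K$, the module $H^j_{\text{\rm\'et}}(X_{K,\Qbar},\Zb/n\Zb)$ has a Galois stable filtration with at most $\lfloor j/2\rfloor+1$ graded pieces, on each of which $\Gal(\Qbar/E_V)$ acts through an abelian quotient.
In particular, all constituents of $H^j_{\text{\rm\'et}}(X_{K,\Qbar},\overline{\mathbb F}_\ell)$ are characters, for every prime $\ell$.
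\end{theorem}

\begin{remark}
There is no condition on $\ell$, on the ramification of $K$ at $\ell$, or on Hecke eigenvalues, and $X_K$ need not be compact.
Any product of $\lfloor j/2\rfloor+1$ operators $\sigma-1$, with $\sigma$ in the commutator subgroup, kills $H^j$ for all $n$ and $K$.
Hence it also kills completed cohomology in degree $j$.
\end{remark}

\subsection{Comparison to Previous Works}
The analogues of Conjecture \ref{conj:NS} over function fields and over local fields were proved by Li-Huerta \cite{LH21,LH22}.
For Shimura varieties of abelian type, Daniels, van Hoften, Kim and Zhang \cite{DHKZ26} obtain a local version at split primes.
Jiang and Pan \cite{JP26} construct an action of a plectic Lie algebra for Hilbert modular varieties.
Our construction is archimedean.
It gives actions of global Galois groups, with arbitrary finite coefficients, but only in a range of degrees.
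We know of no earlier construction over a number field with several commuting global Galois actions attached to one real place.

The idea of controlling a Galois action in a stable range through special subvarieties appears in the work of Feng, Galatius and Venkatesh \cite{FGV22}, who determine the action on symplectic $K$-theory by means of CM points.
Theorem \ref{thm:split} is also related to the Lefschetz properties of arithmetic manifolds, see e.g.\ \cite{Ber06}.
These concern injectivity of restriction maps with complex coefficients, and are proved by spectral methods.
To construct an action on the complex, we need to know how the subvarieties are glued, and we need this integrally.

With complex coefficients, low-degree cohomology is well understood through automorphic forms \cite{BMM16}.
The content of Theorems \ref{thm:galois} and \ref{thm:abelian} lies in torsion coefficients and in the statement about complexes.
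For torsion, the theorems of Emerton-Gee \cite{EG15}, Caraiani-Scholze \cite{CS17} and Koshikawa \cite{Kos20} give vanishing after localization at suitable maximal ideals of the Hecke algebra, in much larger ranges than ours.
Theorem \ref{thm:abelian} is complementary, as it describes the Galois action on the classes that remain.

\subsection{Proof Strategy}
Take $F=\Qb$ and $V$ hermitian of signature $(p,2)$.
Let $P$ be the poset of pairs $(U_1,U_2)$ of orthogonal rational subspaces, each of signature $(*,1)$.
Each pair gives a product of two balls in $\Db_I(V)$.
Balls are contractible, while $\Db_I(V)$ is homotopy equivalent to $\mathbb P^1(\Cb)$.
So we must show that the countable poset $P$ has the homotopy type of $\mathbb P^1(\Cb)$ in low degrees.

We add one leg at a time.
The possible first subspaces are replaced by a simplicial complex $\Sigma$ whose vertices are rational negative lines.
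We compare $\Sigma$ with the manifold of all real negative lines $z$ by an open incidence relation.
The fibers in one direction are homotopy equivalent to Stiefel manifolds.
In the other direction they are subcomplexes $\Sigma_z$ in which any bounded number of vertices can be coned off.
The cone point is found by moving $z$ in an unused positive direction and applying weak approximation.
A theorem of Barmak then shows that $\Sigma_z$ is highly connected.
The comparison of a discrete complex with a manifold through a microfibration is a technique of Weiss and of Galatius and Randal-Williams \cite{GRW18}.

Theorem \ref{thm:abelian} is an Eckmann-Hilton argument.
Modulo the Chern roots, exchanging two legs acts trivially on cohomology.
So two commuting Galois actions coincide, and must be abelian.

\subsection{Outlook and Organization}
Our results fall short of Conjecture \ref{conj:NS} in two ways.
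The range stays well below the middle degree, and we do not treat the elements of the plectic group that permute different real places.
They also give no new information on CM values of Green functions, or on the non-degeneracy of heights asked for in \cite{BLY}.
The reason is that we have no equivariance statement for a CM cycle that does not lie on one of the products.
It would be interesting to lift Kudla's special cycles, with integral coefficients, to the $\Gc_I$-equivariant cohomology of $\Fc_K$.
This would give a stable analogue of the special cycles in \cite{FYZ24}.

Section \ref{sec:prelim} collects the facts we use from linear algebra, topology and the theory of canonical models.
Section \ref{sec:poset} determines the homotopy type of the poset of splittings in low degrees.
Section \ref{sec:diagram} constructs the diagram of products, and Section \ref{sec:proofs} contains the proofs of the theorems above.

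\section{Preliminaries}\label{sec:prelim}
Let $\Kb=\Rb$ if $E=F$, and $\Kb=\Cb$ otherwise.
Dimensions are taken over $E$ or $\Kb$, and we write $Q(x)=(x,x)$.
For a non-degenerate subspace $U\subset V$, we view $H_U$ as the subgroup of $H$ acting trivially on $U^\perp$.

\subsection{Negative Subspaces}
A quadratic or hermitian space over $\Kb$ has \textit{index $e$} if it is non-degenerate of signature $(*,e)$.
In this subsection and in Section \ref{sec:poset}, we ignore orientations.
We write $D_I(V)$ for the unoriented version of $\Db_I(V)$, which depends only on the spaces $V_v$.
For a space $W$ of index $e$, let $D(W)$ be the manifold of its negative definite subspaces of dimension $e$.

\begin{lemma}\label{lemma:linear}\leavevmode
\begin{enumerate}
\item If $W_1\subset W_2\subset W_3$, and $W_1,W_3$ have index $e$, then so does $W_2$.
\item Let $W$ have index $e$ and $z,z'\in D(W)$. There is a path $z_t$ in $D(W)$ from $z'$ to $z$ which depends only on $(z,z',t)$, and does so continuously. In particular $D(W)$ is contractible.
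\item Adding positive definite orthogonal summands to the spaces $V_v$ induces a homotopy equivalence on $D_I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The complement of $W_1$ in $W_3$ is positive definite, hence so is its complement in $W_2$.

(2) Write $x\in z$ as $x'+x''$ with $x'\in z'$ and $x''\perp z'$. Then $x''\in W$, so $Q(x'')\ge0$.
For $x\ne0$ and $t\in[0,1]$, we get $Q(x'+tx'')\le Q(x)<0$.
Put $z_t:=\{x'+tx'':x\in z\}$.

(3) By taking partial sums, tuples of orthogonal negative definite subspaces correspond to flags of negative definite subspaces.
Multiplying the components in the added summand by $t\in[0,1]$ preserves such flags, and gives a deformation retraction.
\end{proof}

We call the path in (2) the \textit{canonical path}.

\subsection{Connectivity}
A map is \textit{$N$-connected} if it is bijective on $\pi_j$ for $j<N$ and surjective on $\pi_N$, for all base points.
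There is no condition if $N<0$.
Such a map induces isomorphisms on homology and cohomology in degrees less than $N$.
These maps are stable under composition and under pullback along fibrations.
A map of homotopy pushouts is $N$-connected if it is so at the three corners.
If $a$ and $b\circ a$ are $N$-connected, then so is $b$.
We also need the following results.

\begin{proposition}\label{prop:top}\leavevmode
\begin{enumerate}
\item \textup{(Barmak, \cite[Theorem 6.4 and Appendix]{Far23})} Let $\Sigma$ be a non-empty simplicial complex in which every subcomplex with at most $2N$ vertices lies in the closed star of a vertex. Then $|\Sigma|$ is $(N-1)$-connected.
\item \textup{(\cite[Proposition 2.7]{GRW18})} A map of semi-simplicial spaces which is $(N-k)$-connected in each degree $k$ has $N$-connected realization.
\item \textup{(\cite[Corollary 2.9]{GRW18})} Let $\Sigma_\bullet$ be a semi-simplicial set, $Z$ a Hausdorff space, and $\Omega_\bullet\subset\Sigma_\bullet\times Z$ a semi-simplicial subspace which is open in each degree. If the fiber of $\Omega_\bullet$ over each $z\in Z$ has $(N-1)$-connected realization, then $|\Omega_\bullet|\to Z$ is $N$-connected.
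\item \textup{(\cite[Proposition 1.6]{Qui78})} A map of posets $f:P'\to P$ is a homotopy equivalence if $f^{-1}(P_{\le x})$ is contractible for all $x\in P$.
\end{enumerate}
\end{proposition}

\subsection{Small Levels and Canonical Models}
\begin{lemma}\label{lemma:small}
Let $K$ be small, $g\in H(\hat F)$ and $k\in gKg^{-1}$.
Suppose that $k$ preserves $W\otimes_F\hat F$ for a subspace $W\subset V$, and acts on it by a rational isometry $\gamma$ of $W$.
If $\gamma$ has finite order, or if $W$ is totally positive definite, then $\gamma=1$.
\end{lemma}

\begin{proof}
Let $L$ and $M\ge3$ be the lattice and the level in the definition of smallness.
Then $\gamma$ preserves the lattice $W\cap g\hat L$, and is congruent to 1 modulo $M$ on it.
If $W$ is totally positive definite, this forces $\gamma$ to have finite order.
Now apply Minkowski's lemma.
\end{proof}

For complete $I$, the stabilizers in $H(F\otimes\Rb)$ of points of $\Db_I(V)$ are compact.
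So the action of $H(F)$ in \eqref{eq:F} is proper and free.
The manifold $\Fc_K$ is a bundle with compact fibers over an arithmetic locally symmetric space, and hence has the homotopy type of a finite complex \cite{BS73}.

We say that a space $W$ over $E$ is \textit{of Shimura type} if it is a hermitian line, or is hermitian and indefinite at some place, or is quadratic and indefinite at some place with all $q_v\in\{0,2\}$.
If $i$ is algebraic, all spaces of type $i$ are of Shimura type. This is the reason for the choice of $d_i$.

\begin{lemma}\label{lemma:models}
For $W$ of Shimura type, $X(W)_K$ has a canonical smooth model over $E_W$.
Let $\gamma:W_1\perp\dots\perp W_r\to W$ be an isometric embedding with totally positive definite complement, where all spaces are of Shimura type, and let $h\in H_W(\hat F)$.
Then the map
\[
\prod_aX(W_a)_{K_a}\to X(W)_K,\qquad([z_a,x_a])_a\mapsto\Big[\gamma\Big(\sum_az_a\Big),\ \gamma(x_1\cdots x_r)\gamma^{-1}h\Big]
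\]
is defined over $E_W$, for all levels at which it is well-defined.
\end{lemma}

\begin{proof}
Let $a\in\Cb^\times$ act by $a/\bar a$ on the negative subspaces, viewing an oriented plane as a complex line, and trivially on their complements.
This defines a Shimura datum of abelian type for $\Res_{F/\Qb}\mathrm U(W)$, resp.\ $\Res_{F/\Qb}\SO(W)$, whose reflex field is contained in $E_W$.
Canonical models exist by \cite{Del79}.
They are compatible with Hecke translations, and with morphisms of Shimura data \cite[Corollaire 5.4]{Del71}.
This proves the hermitian case.

In the quadratic case, dividing by $\SO(W)(F)$ in place of $\mathrm O(W)(F)$ in \eqref{eq:F} gives an unramified double cover of $X(W)_K$.
It is a finite disjoint union of Shimura varieties for $\SO(W)$.
On each of these, the covering involution and the lift of the map in the statement are morphisms of Shimura data followed by Hecke translations.
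So the models and the map descend to the quotients.
\end{proof}

\section{The Poset of Splittings}\label{sec:poset}
In this section, $I$ is any family of legs fitting $V$.
The main result is Proposition \ref{prop:several}.

\subsection{Adapted Maps}
Let $P_I(V)$ be the set of tuples $U=(U_i)_{i\in I}$ of mutually orthogonal subspaces of $V$, with $U_i$ of type $i$.
It is ordered by componentwise inclusion. The subspace
\[
D(U):=\prod_{i\in I}D\big((U_i)_{v_i}\big)\subset D_I(V)
\]
is contractible and increases with $U$. We call a map
\[
\rho_I:|P_I(V)|\to D_I(V)
\]
\textit{adapted} if it sends each closed simplex $U^0<\dots<U^k$ into $D(U^k)$.
Adapted maps exist, by induction on skeleta.
Any two of them are homotopic along canonical paths.

\subsection{The Case of One Leg}\label{subsec:one}
Fix a leg $i=(v,e)$ with $e\le q_v$, and write $d=d_i$ and $D_i=D_{\{i\}}(V)$.
Define a simplicial complex $\Sigma$ as follows.
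Its vertices are the subspaces of type $i$ and dimension exactly $d$.
A finite non-empty set $\sigma$ of vertices is a simplex if their sum $U_\sigma$ has type $i$.
We do not require this sum to be direct.
By Lemma \ref{lemma:linear}(1), non-empty subsets of simplices are simplices.

As above, there is a map $\rho:|\Sigma|\to D_i$ with $\rho(|\sigma|)\subset D(U_\sigma)$ for all $\sigma$.

\begin{proposition}\label{prop:one}
If $p(V)\ge2(N+1)d$, then $\rho$ is $N$-connected.
\end{proposition}

We assume this bound for the rest of the subsection. For a simplex $\sigma$, put
\[
\Omega_\sigma:=\{z\in D_i:\ z\cap U_{\sigma,v}=0\text{ and }U_{\sigma,v}\oplus z\text{ has index }e\}.
\]
This is an open subset of $D_i$.
By Lemma \ref{lemma:linear}(1), we have $\Omega_\sigma\subset\Omega_\tau$ for $\tau\subset\sigma$.
Hence $\Sigma_z:=\{\sigma:z\in\Omega_\sigma\}$ is a subcomplex of $\Sigma$ for each $z\in D_i$.

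\begin{lemma}\label{lemma:stiefel}
If $\dim\sigma\le N$, then $\Omega_\sigma$ is $N$-connected.
\end{lemma}

\begin{proof}
Write $W=U_{\sigma,v}$.
A point $z\in D_i$ lies in $\Omega_\sigma$ if and only if its projection to $W^\perp$ is injective with positive definite image.
Since $z$ is negative definite, this says that $z$ is the graph of a linear map $\alpha:z_0\to W^\perp$, with $z_0\in D(W)$ and
\[
0<Q(\alpha x)<-Q(x)\qquad\text{for all }0\ne x\in z_0.
\]
Trivialize the tautological bundle on the contractible space $D(W)$ isometrically.
Then $\Omega_\sigma$ becomes the product of $D(W)$ with the space of $e$-tuples in $W^\perp$ whose Gram matrix $T$ satisfies $0<T<1$.
The latter is the product of the space of orthonormal $e$-tuples with a convex set of matrices.
So we can drop the condition $T<1$ without changing the homotopy type.

Now decompose $W^\perp$ orthogonally into a positive definite part $\Kb^{p'}$ and a negative definite part.
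Scaling the negative components to zero only increases $T$.
It retracts our space onto the space of linearly independent $e$-tuples in $\Kb^{p'}$, which is $(p'-e-1)$-connected.
Finally, $p'=p_v-(\dim W-e)$ and $\dim W\le(N+1)d$. Therefore
\[
p'-e-1\ge p(V)-(N+1)d-1\ge N.\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:cone}
For every $z\in D_i$, the space $|\Sigma_z|$ is $(N-1)$-connected.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m$ be vertices of $\Sigma_z$, with $0\le m\le2N$.
Let $\sigma$ range over the empty set, for which $U_\sigma:=0$, and the simplices of $\Sigma_z$ on these vertices.
By Proposition \ref{prop:top}(1), it suffices to find a vertex $u$ with $\sigma\cup\{u\}\in\Sigma_z$ for all such $\sigma$.

We first construct $u$ at each real place.
The orthogonal complement of $z+\sum_au_{a,v}$ in $V_v$ has codimension at most $(2N+1)d$.
Intersecting it with a maximal positive definite subspace, we see that it contains a positive definite subspace $R$ of dimension $d$.
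Choose orthogonal bases $r_1,\dots,r_d$ of $R$ and $n_1,\dots,n_e$ of $z$ with $Q(r_a)=1$ and $Q(n_a)=-1$. Put
\[
u_v^*:=\langle r_1+2n_1,\dots,r_e+2n_e,r_{e+1},\dots,r_d\rangle.
\]
Then $u_v^*$ has dimension $d$ and index $e$, and $z\oplus u_v^*=z\perp R$. It follows that
\[
U_{\sigma,v}+z+u_v^*=(U_{\sigma,v}\oplus z)\perp R.
\]
At a real place $w\ne v$, the same count gives a positive definite $u_w^*\subset V_w$ of dimension $d$, orthogonal to all $u_{a,w}$.
These subspaces satisfy the following conditions for all $\sigma$.
\begin{enumerate}
\item[(a)] The space $u_v^*$ has index $e$.
\item[(b)] The sum $U_{\sigma,v}+z+u_v^*$ is direct and has index $e$.
\item[(c)] For $w\ne v$, the sum $U_{\sigma,w}+u_w^*$ is direct and positive definite.
\end{enumerate}

These are finitely many open conditions on bases of the $u_w^*$.
Since $V$ is dense in $\prod_wV_w$, they are also satisfied by the completions of some $d$-dimensional subspace $u\subset V$.
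By (a), (b) and Lemma \ref{lemma:linear}(1), the space $U_{\sigma,v}+u_v$ has index $e$.
Together with (c), this shows that $u$ is a vertex and $\sigma\cup\{u\}$ is a simplex of $\Sigma$.
By (b), it belongs to $\Sigma_z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:one}]
Order the vertices, so that $\Sigma$ becomes a semi-simplicial set $\Sigma_\bullet$, and put
\[
\Omega_k:=\coprod_{\sigma\in\Sigma_k}\Omega_\sigma\subset\Sigma_k\times D_i.
\]
The projection $a:|\Omega_\bullet|\to|\Sigma|$ is $N$-connected by Lemma \ref{lemma:stiefel} and Proposition \ref{prop:top}(2).
The projection $b:|\Omega_\bullet|\to D_i$ is $N$-connected by Lemma \ref{lemma:cone} and Proposition \ref{prop:top}(3).
For $(y,z)\in|\sigma|\times\Omega_\sigma$, both $\rho(y)$ and $z$ lie in the space $U_{\sigma,v}\oplus z$ of index $e$.
The canonical path between them does not depend on $\sigma$, so these paths define a homotopy from $\rho\circ a$ to $b$.
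Hence $\rho$ is $N$-connected.
\end{proof}

\subsection{The Case of Several Legs}
\begin{proposition}\label{prop:several}
If $I$ fits $V$ and $p(V)\ge(N+1)c(I)$, then every adapted map $\rho_I:|P_I(V)|\to D_I(V)$ is $N$-connected.
\end{proposition}

\begin{proof}
We use induction on $|I|$, with $c(\emptyset):=0$. For empty $I$, both sides are points.
Otherwise write $I=\{i\}\sqcup I'$, and let $\Sigma$ and $\rho$ be as in Section \ref{subsec:one} for the leg $i$.
Since $c(I)\ge2d_i$, the map $\rho$ is $N$-connected.

Consider the poset
\[
\tilde P:=\{(\sigma,U'):\ \sigma\in\Sigma,\ U'\in P_{I'}(U_\sigma^\perp)\}
\]
with the product order.
It is closed downwards in $\Sigma\times P_{I'}(V)$, so its realization is
\[
T=\bigcup_{\sigma\in\Sigma}|\sigma|\times|P_{I'}(U_\sigma^\perp)|\ \subset\ |\Sigma|\times|P_{I'}(V)|.
\]
Define $f:\tilde P\to P_I(V)$ by $f(\sigma,U')=(U_\sigma,U')$.
For $U=(U_i,U')\in P_I(V)$, Lemma \ref{lemma:linear}(1) shows that every finite non-empty set of vertices contained in $U_i$ is a simplex.
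There is at least one such vertex, because $U_i$ is dense in $(U_i)_{v_i}$.
So $f^{-1}(P_I(V)_{\le U})$ is the product of a non-empty directed poset with $P_{I'}(V)_{\le U'}$, and is contractible.
By Proposition \ref{prop:top}(4), $f$ is a homotopy equivalence.

Choose an adapted map $\rho_{I'}$ for $V$.
The maps $\rho_I\circ|f|$ and $\rho\times\rho_{I'}$ both send a simplex of $|\tilde P|$ with largest element $(\sigma,U')$ into $D(U_\sigma,U')$.
They are therefore homotopic along canonical paths.
It remains to show that $\rho\times\rho_{I'}:T\to D_I(V)$ is $N$-connected.

The projection $D_I(V)\to D_i$ is a fiber bundle, since it is equivariant for $H(F\otimes\Rb)$, which acts transitively on $D_i$.
Its fiber over $z$ is $D_{I'}(z^\perp)$, where $z^\perp$ indicates that $V_{v_i}$ is replaced by the complement of $z$.
Let $T'\to|\Sigma|$ be the pullback of this bundle by $\rho$.
Then $T'\to D_I(V)$ is $N$-connected, and our map factors through a map $T\to T'$ over $|\Sigma|$.

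Let $\sigma$ have dimension at most $N$. Over a point $y\in|\sigma|$, the map
\begin{equation}\label{eq:piece}
|\sigma|\times|P_{I'}(U_\sigma^\perp)|\longrightarrow T'|_{|\sigma|}
\end{equation}
is the composite
\[
|P_{I'}(U_\sigma^\perp)|\longrightarrow D_{I'}(U_\sigma^\perp)\subset D_{I'}(\rho(y)^\perp).
\]
The inclusion is a homotopy equivalence by Lemma \ref{lemma:linear}(3), because $\rho(y)\in D(U_\sigma)$.
The first map is adapted, the family $I'$ fits $U_\sigma^\perp$, and
\[
p(U_\sigma^\perp)\ge p(V)-(N+1)d_i\ge(N+1)c(I').
\]
By induction, the composite is $N$-connected.
Thus \eqref{eq:piece} is a map of fiber bundles which is $N$-connected on fibers.
It is therefore $N$-connected, and so is its restriction over the boundary of $|\sigma|$.

Let $T_k$ and $T'_k$ be the parts of $T$ and $T'$ over the $k$-skeleton of $\Sigma$.
They are obtained from $T_{k-1}$ and $T'_{k-1}$ by attaching the two sides of \eqref{eq:piece}, for all $\sigma$ of dimension $k$, along the parts over the boundary of $|\sigma|$.
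These are homotopy pushouts, so $T_k\to T'_k$ is $N$-connected for $k\le N$ by induction on $k$.
The inclusion $T_N\subset T$ only adds cells of dimension greater than $N$, and $T'_N\subset T'$ is the pullback of an $N$-connected map along a fibration.
Both are $N$-connected, and hence so is $T\to T'$.
\end{proof}

We now restore the orientations.
Let $\Db(U)$ be the preimage of $D(U)$ under the finite covering $\Db_I(V)\to D_I(V)$.
Define a semi-simplicial space by
\[
\Bb_k:=\coprod_{U^0<\dots<U^k}\Db(U^0).
\]
Its face maps delete a term of the chain, using the inclusion $\Db(U^0)\subset\Db(U^1)$ when this is the first term.

\begin{corollary}\label{cor:B}
Under the hypotheses of Proposition \ref{prop:several}, the $H(F)$-equivariant map $|\Bb_\bullet|\to\Db_I(V)$ is $N$-connected.
\end{corollary}

\begin{proof}
This map is the pullback of its unoriented version along a covering, so we may ignore orientations.
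The projection $|\Bb_\bullet|\to|P_I(V)|$ is then a weak equivalence by Proposition \ref{prop:top}(2).
Its composite with $\rho_I$ is homotopic to the map in question, along canonical paths in the spaces $D(U^k)$.
\end{proof}

\section{The Diagram of Products}\label{sec:diagram}
From now on $I$ is non-empty and complete.
We pass to the quotient by $H(F)$, keeping track of the individual factors.

\subsection{The Index Category}\label{subsec:J}
An object of $\Jc$ is a pair $(U^\bullet,g)$ of a chain $U^\bullet=(U^0<\dots<U^k)$ in $P_I(V)$ and a coset $g\in H(\hat F)/K$.
We attach to it the groups
\[
H_i:=H_{U_i^0},\qquad H_*:=\prod_{i\in I}H_i\subset H,\qquad K_i:=H_i(\hat F)\cap gKg^{-1}.
\]
The groups $K_i$ are small. We use primes for the groups attached to a second object.

A morphism $(U^\bullet,g)\to(U'^\bullet,g')$ is represented by a pair $(\gamma,h)\in H(F)\times H'_*(\hat F)$ such that
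\[
U'^\bullet\text{ is a subchain of }\gamma U^\bullet,\qquad\gamma g=hg'.
\]
We identify $(\gamma,h)$ with $(\delta\gamma,\delta h\kappa)$ for $\delta\in H'_*(F)$ and $\kappa\in\prod_iK_i'$.
For such a pair we have $\gamma U_i^0\subset U_i'^0$.
The components of $h$ other than $h_i$ commute with $H_i'(\hat F)$, and $h^{-1}\gamma$ sends $g$ to $g'$. Hence
\begin{equation}\label{eq:level}
h_i^{-1}\gamma K_i\gamma^{-1}h_i=h^{-1}\gamma K_i\gamma^{-1}h\subset K_i'.
\end{equation}
Composition is given by
\[
(\gamma',h')\circ(\gamma,h):=(\gamma'\gamma,\ \gamma'h\gamma'^{-1}h'),
\]
which is compatible with the identifications by \eqref{eq:level}.

Define $Y_i(U^\bullet,g):=X(U_i^0)_{K_i}$, and let $(\gamma,h)$ act by
\begin{equation}\label{eq:Yi}
[z,x]\longmapsto[\gamma z,\ \gamma x\gamma^{-1}h_i].
\end{equation}
This is well-defined by \eqref{eq:level}.
It depends only on the class of $(\gamma,h)$, and respects composition.
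If $i$ is algebraic, it is defined over $E_i$ by Lemma \ref{lemma:models}.

\subsection{The Homotopy Colimit}
Write $Y:=\prod_iY_i$, viewed as a functor to topological spaces, and put
\[
S_k:=H(F)\backslash\big(\Bb_k\times H(\hat F)/K\big).
\]
These form a semi-simplicial space over $\Fc_K$. For each object of $\Jc$, we have the map
\begin{equation}\label{eq:chart}
Y(U^\bullet,g)\to S_k,\qquad([z_i,x_i])_i\mapsto\Big[U^\bullet,(z_i)_i,\Big(\prod_ix_i\Big)g\Big].
\end{equation}
These maps carry the morphisms of $\Jc$ to face maps of $S_\bullet$.
In particular, they give compatible maps $Y\to\Fc_K$.

\begin{proposition}\label{prop:hocolim}
The induced map $\hocolim_{\Jc}Y\to|S_\bullet|$ is a weak equivalence.
\end{proposition}

\begin{proof}
Let $\Jc_k$ be the full subcategory on the chains with $k+1$ terms.
It is a groupoid, the inverse of $(\gamma,h)$ being $(\gamma^{-1},\gamma^{-1}h^{-1}\gamma)$.
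Deleting terms of a chain, and keeping $(\gamma,h)$, makes $\Jc_\bullet$ a semi-simplicial groupoid.
Since $\sum_i\dim U_i$ increases strictly along a chain, a morphism of $\Jc$ determines which terms are deleted.
It factors uniquely as this deletion, represented by $(1,1)$, followed by a morphism in some $\Jc_k$.
Thus $\Jc$ is the Grothendieck construction of $\Jc_\bullet$, and $\hocolim_\Jc Y$ is weakly equivalent to the realization of $k\mapsto\hocolim_{\Jc_k}Y$.
So it suffices to show that $\hocolim_{\Jc_k}Y\to S_k$ is a weak equivalence.

The images of the maps \eqref{eq:chart} are open and cover $S_k$.
Two of them are equal if the objects are isomorphic in $\Jc_k$, and disjoint otherwise.
It remains to show that the automorphism group of $(U^\bullet,g)$ is finite and acts freely on $Y(U^\bullet,g)$, with quotient the image of \eqref{eq:chart}.

Since $I$ is complete, the space $W:=(\sum_iU_i^0)^\perp$ is totally positive definite.
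An element $\gamma\in H(F)$ stabilizing $U^\bullet$ can be written as $\delta\gamma_0$, with $\delta\in H_*(F)$ and $\gamma_0\in H_W(F)$.
If moreover $\gamma g\in H_*(\hat F)g$, then some element of $gKg^{-1}$ acts on $W$ by $\gamma_0$.
Lemma \ref{lemma:small} then gives $\gamma_0=1$.

Put $K_*:=H_*(\hat F)\cap gKg^{-1}$.
By the last paragraph, every automorphism is represented by a pair $(1,h)$ with $h\in K_*$.
So the automorphisms form the finite group $K_*/\prod_iK_i$, acting by right translation.
For the same reason, the image of \eqref{eq:chart} is
\[
H_*(F)\backslash\big(\Db(U^0)\times H_*(\hat F)/K_*\big),
\]
which is the quotient of $Y(U^\bullet,g)$ by this group.
Finally, suppose that $h\in K_*$ fixes $[z,x]$.
Then $xh=\delta x\kappa$, where $\delta\in H_*(F)$ fixes $z$ and $\kappa\in\prod_iK_i$.
The element $\delta$ fixes $(z,xg)\in\Db_I(V)\times H(\hat F)/K$, on which $H(F)$ acts freely.
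Hence $\delta=1$ and $h=\kappa$.
\end{proof}

\subsection{Tautological Bundles}
\begin{lemma}\label{lemma:bundle}
Suppose that $z_i$ is a complex line or an oriented real plane.
There is a line bundle on the diagram of $E_i$-varieties $Y_i$ whose underlying topological bundle, compatibly with all transition maps, is the tautological bundle with fiber $z_i$ or its dual.
\end{lemma}

\begin{proof}
Let $V^+:=V\perp E$, where $E$ carries the standard positive definite form.
Choose a small subgroup $K^+\subset H_{V^+}(\hat F)$ containing $K$, for instance a principal congruence subgroup. Put
\[
Y_i^+(U^\bullet,g):=X(U_i^0\perp E)_{K_i^+},\qquad K_i^+:=H_{U_i^0\perp E}(\hat F)\cap gK^+g^{-1}.
\]
Formula \eqref{eq:Yi} makes $Y_i^+$ a functor to $E_i$-varieties.
The natural transformation $Y_i\to Y_i^+$ is unramified, and is defined over $E_i$ by Lemma \ref{lemma:models}.
Its normal bundle has fiber $\mathrm{Hom}_\Kb(z_i,\Kb)$ at $[z_i,x]$.
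On these fibers, a morphism $(\gamma,h)$ induces the isomorphism given by $\gamma$.
So the normal bundles form the required line bundle.
\end{proof}

\section{Proofs of Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:split}]
The diagram was constructed in Section \ref{subsec:J}, where we also verified (1).
The pullback of $|S_\bullet|\to\Fc_K$ along the covering $\Db_I(V)\times H(\hat F)/K\to\Fc_K$ is a disjoint union of copies of the map in Corollary \ref{cor:B}.
Hence $|S_\bullet|\to\Fc_K$ is $N$-connected, and (2) follows from Proposition \ref{prop:hocolim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
For algebraic $i$, let $A_i:=R\Gamma_{\text{\'et}}(Y_{i,\Qbar},\Lambda)$.
This is a contravariant functor from $\Jc$ to the derived $\infty$-category of discrete $\Lambda[\Gal(\Qbar/E_i)]$-modules.
Its values are perfect complexes on the \'etale site of $\mathrm{Spec}\,E_i$, hence dualizable.
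For the other legs, let $A_i$ be the singular cochain complex of $Y_i$, which is also perfect.
In the derived $\infty$-category of discrete $\Lambda[\Gc_I]$-modules, define
\[
\mathbf M:=\hocolim_\Jc\ \bigotimes_{i\in I}A_i^\vee.
\]
Here the tensor product is derived, and the $i$-th factor of $\Gc_I$ acts on $A_i$ only.

The functor forgetting the action of $\Gc_I$ is exact and commutes with direct sums, so it commutes with homotopy colimits.
By Artin's comparison theorem and the K\"unneth formula, the complex underlying $\mathbf M$ is the singular chain complex of $\hocolim_\Jc Y$.
By Theorem \ref{thm:split}, its truncation to homological degrees less than $N$ is that of the chain complex of $\Fc_K$.
This truncation is bounded with finite homology, so it is represented by a bounded complex of finite $\Lambda[\Gc_I]$-modules.
Since $\Lambda$ is self-injective, its $\Lambda$-dual is a lift of $\tau^{<N}R\Gamma(\Fc_K,\Lambda)$.

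(1) The action on cohomology can also be read off from
\[
\mathbf A:=\holim_{\Jc^{\mathrm{op}}}\ \bigotimes_{i\in I}A_i,
\]
which is the cochain algebra of $\hocolim_\Jc Y$.
Here we regard $\Gc_I$ as an abstract group.
It acts on each $A_i$ by algebra automorphisms, hence also on $\mathbf A$.
So it respects cup products.

If $K'\subset aKa^{-1}$, then $gK'\mapsto gaK$ defines a functor between the index categories for $K'$ and $K$.
It is covered by the natural projections between the spaces $Y_i$, which are defined over $E_i$ for algebraic $i$.
On homotopy colimits, the resulting map lies over the translation $\Fc_{K'}\to\Fc_K$.
Hence pullback by this translation is equivariant.

(2) Apply the Kummer sequence on the diagram of $E_i$-schemes $Y_i$ to the line bundle of Lemma \ref{lemma:bundle}.
We obtain a Galois invariant class in $H^2(\holim A_i)\otimes\mu_n$.
The map $\holim A_i\to\mathbf A$ is $\Gc_I$-equivariant, where $\Gc_I$ acts on the source through its $i$-th factor.
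After trivializing $\mu_n$ by $e^{2\pi\sqrt{-1}/n}$, it sends this class to the pullback of $\pm c_i$.

(3) Exchanging $U_i$ and $U_{i'}$ is an automorphism of $\Jc$.
It interchanges the functors $Y_i$ and $Y_{i'}$ to varieties over $E_i=E_{i'}$, and fixes the other functors.
The induced involution of $\hocolim_\Jc Y$ lies over $s$.
On $\mathbf A$ it exchanges two tensor factors together with their Galois actions.

(4) By Lemma \ref{lemma:models}, the maps $\prod_iY_i\to X_K$ are defined over $E_V$.
The K\"unneth isomorphism for this product of varieties is natural, and equivariant for the diagonal action of $\Gal(\Qbar/E_V)$.
We therefore get an equivariant map $\mathbf M\to R\Gamma_{\text{\'et}}(X_{K,\Qbar},\Lambda)^\vee$.
Truncating and dualizing gives the claim.
\end{proof}

Corollary \ref{cor:plectic} is the case $\Fc_K=X_K$ of Theorem \ref{thm:galois}(4).
It remains to prove the application to the ordinary Galois action.

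\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $I$ consist of $q_v$ copies of the leg $(v,1)$ for each $v$, and put $N:=j+1$.
Then $c(I)=q+1$, so Theorem \ref{thm:galois} applies.
The group $\Gc_I$ acts by automorphisms on the graded ring
\[
R:=H^*(\Fc_K,\Lambda)/H^{\ge N}(\Fc_K,\Lambda).
\]
By Theorem \ref{thm:galois}(2), the ideal $\cf\subset R$ generated by the classes $c_i$ is $\Gc_I$-stable.
The map $\Fc_K\to X_K$ is an iterated projective bundle.
So $H^*(X_K,\Lambda)$ injects into $H^*(\Fc_K,\Lambda)$, and generates it together with the $c_i$.
In particular, it surjects onto $R/\cf$.

Let $i\in I$. Since no $q_v$ equals 1, there is a second copy $i'$ of the same leg.
The involution $s$ exchanging them is a map over $X_K$, and it permutes the classes $c_i$.
It therefore acts trivially on $R/\cf$.
By Theorem \ref{thm:galois}(3), the operators $\sigma^{(i)}$ and $\sigma^{(i')}$ agree on $R/\cf$.
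For $\sigma,\tau\in\Gal(\Qbar/E_i)$, we then have
\[
\sigma^{(i)}\tau^{(i)}=\sigma^{(i)}\tau^{(i')}=\tau^{(i')}\sigma^{(i)}=\tau^{(i)}\sigma^{(i)}\qquad\text{on }R/\cf.
\]
Hence $\Gc_I$ acts on $R/\cf$ through an abelian quotient.

Multiplication by the monomials of degree $a$ in the $c_i$ exhibits $\cf^a/\cf^{a+1}$ as a quotient of a sum of twists of $R/\cf$ by characters.
So the action on $\cf^a/\cf^{a+1}$ is abelian as well.
The ideal $\cf^a$ vanishes in degree $j$ once $2a>j$.
By Theorem \ref{thm:galois}(4), the intersections of the $\cf^a$ with $H^j(X_K,\Lambda)$ form the required filtration.
\end{proof}

\begin{thebibliography}{DHKZ26}

\bibitem[Ber06]{Ber06}
N.~Bergeron.
\newblock Propri\'et\'es de Lefschetz automorphes pour les groupes unitaires et orthogonaux.
\newblock {\em M\'em. Soc. Math. Fr.}, 106, 2006. arXiv:math/0503062.

\bibitem[BLY22]{BLY}
J.~H. Bruinier, Y.~Li, and T.~Yang.
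\newblock Deformations of theta integrals and a conjecture of Gross-Zagier.
\newblock arXiv preprint, 2022.

\bibitem[BMM16]{BMM16}
N.~Bergeron, J.~Millson, and C.~Moeglin.
\newblock The Hodge conjecture and arithmetic quotients of complex balls.
\newblock {\em Acta Math.}, 216, 2016. arXiv:1306.1515.

\bibitem[BS73]{BS73}
A.~Borel and J.-P. Serre.
\newblock Corners and arithmetic groups.
\newblock {\em Comment. Math. Helv.}, 48, 1973.

\bibitem[CS17]{CS17}
A.~Caraiani and P.~Scholze.
\newblock On the generic part of the cohomology of compact unitary Shimura varieties.
\newblock {\em Ann. of Math. (2)}, 186, 2017. arXiv:1511.02418.

\bibitem[Dar04]{Dar04}
H.~Darmon.
\newblock {\em Rational points on modular elliptic curves}.
\newblock CBMS Regional Conference Series in Mathematics 101, Amer. Math. Soc., 2004.

\bibitem[Del71]{Del71}
P.~Deligne.
\newblock Travaux de Shimura.
\newblock S\'eminaire Bourbaki, Exp.~389, Lecture Notes in Math. 244, Springer, 1971.

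\bibitem[Del79]{Del79}
P.~Deligne.
\newblock Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques.
\newblock Proc. Sympos. Pure Math. 33, Part 2, Amer. Math. Soc., 1979.

\bibitem[DHKZ26]{DHKZ26}
P.~Daniels, P.~van Hoften, D.~Kim, and M.~Zhang.
\newblock Igusa stacks and the cohomology of Shimura varieties II.
\newblock arXiv:2603.24921, 2026.

\bibitem[Dri80]{Dri80}
V.~G. Drinfeld.
\newblock Langlands' conjecture for $\mathrm{GL}(2)$ over functional fields.
\newblock In {\em Proceedings of the International Congress of Mathematicians (Helsinki, 1978)}, 1980.

\bibitem[EG15]{EG15}
M.~Emerton and T.~Gee.
\newblock $p$-adic Hodge-theoretic properties of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura varieties.
\newblock {\em Algebra Number Theory}, 9, 2015. arXiv:1203.4963.

\bibitem[Far23]{Far23}
M.~Farber, with an appendix by J.~A. Barmak.
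\newblock Large simplicial complexes: universality, randomness, and ampleness.
\newblock arXiv:2301.07404, 2023.

\bibitem[FGV22]{FGV22}
T.~Feng, S.~Galatius, and A.~Venkatesh.
\newblock The Galois action on symplectic $K$-theory.
\newblock {\em Invent. Math.}, 230, 2022.

\bibitem[FYZ24]{FYZ24}
T.~Feng, Z.~Yun, and W.~Zhang.
\newblock Higher Siegel-Weil formula for unitary groups: the non-singular terms.
\newblock {\em Invent. Math.}, 235, 2024.

\bibitem[GRT14]{GRT14}
P.~Griffiths, C.~Robles, and D.~Toledo.
\newblock Quotients of non-classical flag domains are not algebraic.
\newblock {\em Algebr. Geom.}, 1, 2014.

\bibitem[GRW18]{GRW18}
S.~Galatius and O.~Randal-Williams.
\newblock Homological stability for moduli spaces of high dimensional manifolds.~I.
\newblock {\em J. Amer. Math. Soc.}, 31, 2018. arXiv:1403.2334.

\bibitem[JP26]{JP26}
Y.~Jiang and L.~Pan.
\newblock Plectic Lie algebra action on Hilbert modular varieties.
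\newblock arXiv:2609.34465, 2026.

\bibitem[Kos20]{Kos20}
T.~Koshikawa.
\newblock Vanishing theorems for the mod $p$ cohomology of some simple Shimura varieties.
\newblock {\em Forum Math. Sigma}, 8, 2020. arXiv:1910.03147.

\bibitem[Laf18]{Laf18}
V.~Lafforgue.
\newblock Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale.
\newblock {\em J. Amer. Math. Soc.}, 31, 2018.

\bibitem[LH21]{LH21}
S.~D. Li-Huerta.
\newblock The plectic conjecture over function fields.
\newblock arXiv:2106.05382, 2021.

\bibitem[LH22]{LH22}
S.~D. Li-Huerta.
\newblock The plectic conjecture over local fields.
\newblock arXiv:2208.09962, 2022.

\bibitem[NS16]{NS16}
J.~Nekov\'a\v{r} and A.~J. Scholl.
\newblock Introduction to plectic cohomology.
\newblock In {\em Advances in the theory of automorphic forms and their $L$-functions}, Contemp. Math. 664, Amer. Math. Soc., 2016.

\bibitem[Qui78]{Qui78}
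D.~Quillen.
\newblock Homotopy properties of the poset of nontrivial $p$-subgroups of a group.
\newblock {\em Adv. Math.}, 28, 1978.

\bibitem[YZ17]{YZ17}
Z.~Yun and W.~Zhang.
\newblock Shtukas and the Taylor expansion of $L$-functions.
\newblock {\em Ann. of Math. (2)}, 186, 2017.

\end{thebibliography}
\end{document}
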